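\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Expl}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\HOM}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ind}{ind}

\title{Failure of the DK-hypothesis for singular minimal models in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

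\begin{document}

\begin{abstract}
We construct a finite subgroup of $SL(4,\C)$ whose equivariant derived category cannot be realized on any $\mathbf{Q}$-factorial terminalization of the quotient. We also construct a smooth Calabi--Yau fourfold whose derived category cannot be realized on one of its flops. This remains true when the singular variety is replaced by a Deligne--Mumford stack, a sheaf of algebras, or a categorical resolution linear over it. Thus Kawamata's derived McKay correspondence for $GL(3,\C)$ has no extension of this kind to any higher dimension. The obstruction is a parity invariant of ordinary double points in codimension three.
\end{abstract}

\maketitle

\section{introduction}

We prove two theorems about a singular minimal model $Y$. They are stated for an arbitrary \emph{categorical model} of $Y$. This is a $Y$-linear category with coherent sheaves of morphisms, which contains the structure sheaf over the smooth locus, and whose objects extend \'etale locally across the singular locus (Definition~\ref{model}). The notion covers the usual candidates for the derived category of $Y$: coherent sheaves on $Y$ or on an associated Deligne--Mumford stack, modules over a noncommutative crepant resolution, and $Y$-linear categorical resolutions inside a resolution of singularities.

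\begin{Thm}\label{main}
For every $n\ge 4$ there is a subgroup $G\subset SL(n,\C)$ of order $240$ with the following property. Let $Y\to \C^n/G$ be any $\mathbf{Q}$-factorial terminalization, and let $\D$ be any categorical model of $Y$. Then there is no fully faithful functor
\[
\D\longrightarrow D^b(\coh([\C^n/G])).
\]
For $n=4$ the singularity $\C^4/G$ is isolated.
\end{Thm}

\begin{Thm}\label{flop}
For every $n\ge 4$ there are a smooth projective $n$-fold $X$ with trivial canonical bundle and a flop $X\dashrightarrow Y$ such that no categorical model of $Y$ admits a fully faithful functor to $D^b(\coh(X))$. The variety $Y$ is projective with terminal hypersurface singularities. For $n=4$, the variety $X$ is simply connected and $Y$ is locally factorial.
\end{Thm}

Both bounds on $n$ are sharp. For a finite subgroup of $GL(3,\C)$, Kawamata \cite{GL3} embeds the derived category of the stack associated to a suitable maximal $\mathbf{Q}$-factorial terminalization into the equivariant derived category. His theorem extends that of Bridgeland--King--Reid \cite{BKR} for $SL(3,\C)$. A flop of a smooth threefold induces a derived equivalence by Bridgeland \cite{Bridgeland}.

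The proofs also show that the varieties $Y$ have neither a noncommutative crepant resolution nor a strongly crepant categorical resolution inside a resolution of singularities. So the existence of such resolutions is not preserved by flops.

Our varieties $Y$ have singularities which are not quotient singularities. The conjectures of Reid and of Bondal--Orlov for \emph{smooth} crepant resolutions are not decided here. The theorems also say nothing about categories attached to $Y$ which are not linear over $Y$.

Section 2 gives the background and the definitions, and Section 3 lists the results we quote. The obstruction is established in Sections 4 and 5, and the examples are constructed in Sections 6 and 7. Varieties are defined over $\C$, and functors are exact and $\C$-linear.

\section{DK-hypothesis for singular varieties}

According to the DK-hypothesis (\cite{BO}, \cite{DK}), a birational map which preserves the canonical divisor should preserve the derived category. Minimal models are singular in general, so one has to decide which category to attach to a singular variety.

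For Gorenstein terminal threefolds the bounded derived category of coherent sheaves is invariant under flops (\cite{Chen}). For quotient singularities one passes to the associated smooth stack (\cite{Francia}), and this gives the McKay correspondence for abelian groups in every dimension (\cite{toricIII}). More general replacements are the noncommutative crepant resolutions of Van den Bergh \cite{VdB} and the categorical resolutions of Kuznetsov \cite{Kuz}. In \cite[\S 5]{GL3} Kawamata expresses the expectation that minimal terminalizations have equivalent derived categories once these are suitably defined.

Two recent counterexamples concern neighbouring statements. Zhang and Zhang \cite{ZZ} show that an inequality of canonical divisors between smooth varieties need not give a fully faithful functor. Hu and Schimpf \cite{HS} show that strongly crepant categorical resolutions are not unique. Their example, like ours, has ordinary double points in codimension three. Our theorems concern equalities of canonical divisors, and the existence of a suitable category.

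We write $Y_{\sm}$ for the smooth locus of $Y$. For a $Y$-linear category $\D$, we write $\D_U$ for its base change along $U\to Y$, and $\HOM_Y(E,F)$ for the complex of sheaves of morphisms. These notions are recalled in the next section.

\begin{Defn}\label{model}
A \emph{categorical model} of a normal variety $Y$ is a $Y$-linear category $\D$ with the following properties.
\begin{enumerate}
\item[(a)] For all $E,F\in\D$, the cohomology sheaves of $\HOM_Y(E,F)$ are coherent.
\item[(b)] There is an object $O\in\D_{Y_{\sm}}$ such that $\HOM_{Y_{\sm}}(O,O)\cong\OO_{Y_{\sm}}$.
\item[(c)] For every \'etale morphism $U\to Y$ with $U$ affine, the restriction $\D_U\to\D_{U_{\sm}}$ is essentially surjective.
\end{enumerate}
\end{Defn}

We assume neither smoothness nor crepancy, and we do not ask for a $t$-structure.

\begin{Expl}\label{examples}
Let $f:W\to Y$ be a proper morphism from a Deligne--Mumford stack, and let $\mathcal{A}$ be a sheaf of $\OO_W$-algebras which is coherent as a module. We claim that $\D=D^b(\coh(W,\mathcal{A}))$ satisfies (a) and (c).

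Property (a) holds because $\HOM_Y(E,F)=Rf_*R\HOM_{\mathcal{A}}(E,F)$. Let $U\to Y$ be separated, \'etale and of finite type, and let $\pi:W_U\to W$ be its base change. By flat base change, $\D_U$ is a full thick subcategory of $D^b(\coh(W_U,\pi^*\mathcal{A}))$. An object $E$ of the latter is a direct summand of $\pi^*R\pi_*E$, because the diagonal of $\pi$ is open and closed. Write $R\pi_*E$ as a filtered union of uniformly bounded coherent complexes $E_\alpha$. The split injection factors through some $\pi^*E_\alpha$, so $E\in\D_U$. Thus (c) follows from the extension of bounded coherent complexes from an open substack.

Every $Y$-linear semi-orthogonal component of $\D$ also satisfies (a) and (c), since one can first extend an object and then project it to the component. In particular the following are categorical models:
\begin{itemize}
\item $D^b(\coh(W))$, if $W\to Y$ is an isomorphism over $Y_{\sm}$;
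\item $D^b(\coh(Y,\mathcal{A}))$, if $\mathcal{A}|_{Y_{\sm}}$ is the endomorphism algebra of a non-zero vector bundle, as it is for a noncommutative crepant resolution;
\item any $Y$-linear semi-orthogonal component of $D^b(\coh(W))$ containing $\OO_W$, if $W\to Y$ is a resolution of singularities.
\end{itemize}
\end{Expl}

An object of $\D$ is \emph{supported at} a closed point $y$ if its restriction to $Y\setminus\{y\}$ is zero.

\begin{Defn}\label{CY}
Let $n=\dim Y$. A categorical model $\D$ is \emph{Calabi--Yau} if the following hold.
\begin{enumerate}
\item For $E,F\in\D$, we have $\Hom(E,F[i])=0$ for all but finitely many $i$.
\item For each closed point $y$ there is a bifunctorial isomorphism
\[
\Hom(A,F)\cong\Hom(F,A[n])^*,
\]
where $A\in\D$ is supported at $y$ and $F\in\D$ is arbitrary.
\end{enumerate}
\end{Defn}

Suppose that $Y$ is Gorenstein. For a noncommutative crepant resolution, or a strongly crepant categorical resolution, the complexes $\HOM_Y(E,F)$ are bounded and
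\[
\HOM_Y(F,E)\cong R\HOM(\HOM_Y(E,F),\OO_Y)
\]
bifunctorially. These models are therefore Calabi--Yau, by local duality.

\section{known results}

A \emph{$Y$-linear category} is a small idempotent complete stable $\infty$-category with a module structure over the category $\Perf(Y)$ of perfect complexes. Its base change along $\pi:U\to Y$ is $\D_U=\D\otimes_{\Perf(Y)}\Perf(U)$. The functors in Theorems~\ref{main} and~\ref{flop} need only be defined on the underlying triangulated categories.

\begin{Thm}[{\cite[\S 2]{Perry}}]\label{linear}
Let $\D$ be a $Y$-linear category and let $E,F\in\D$.
\begin{enumerate}
\item There is a quasi-coherent complex $\HOM_Y(E,F)$ such that
\[
\Hom(K,\HOM_Y(E,F))\cong\Hom(E\otimes K,F)
\]
functorially for $K\in\Perf(Y)$. For $K,K'\in\Perf(Y)$ we have
\[
\HOM_Y(E\otimes K,F\otimes K')\cong\HOM_Y(E,F)\otimes K^\vee\otimes K'.
\]
\item $\HOM_U(\pi^*E,\pi^*F)\cong L\pi^*\HOM_Y(E,F)$.
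\item If $U$ is affine, then the objects $\pi^*E$ generate $\D_U$ as a thick subcategory.
\end{enumerate}
\end{Thm}

Let $g\in SL(n,\C)$ have finite order, with eigenvalues $e^{2\pi i\lambda_j}$, where $0\le\lambda_j<1$. Its \emph{age} is $\sum\lambda_j$, and it is \emph{junior} if its age is $1$. Let $v_g$ be the monomial valuation with weights $\lambda_j$ in coordinates which diagonalize $g$.

\begin{Thm}[\cite{IR}]\label{IR}
Let $G\subset SL(n,\C)$ be finite. Restricting $v_g$ to the function field of $\C^n/G$ gives a bijection between the junior conjugacy classes of $G$ and the exceptional prime divisors of discrepancy $0$ over $\C^n/G$.
\end{Thm}

For such $G$, a \emph{$\mathbf{Q}$-factorial terminalization} is a projective crepant birational morphism $Y\to\C^n/G$ with $Y$ terminal and $\mathbf{Q}$-factorial. It exists by \cite{BCHM}, and its exceptional divisors are exactly those in Theorem~\ref{IR}. The minimal and maximal terminalizations of \cite{GL3} are the same notion in this case.

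We also use two facts of commutative algebra. The first is local duality: if $(R,\m)$ is a Gorenstein local ring of dimension $n$ and $P\in D^b(\mathrm{mod}\,R)$, then the Matlis dual of $H^{n-i}_{\m}(P)$ is the completion of $\Ext^i_R(P,R)$. The second is that finitely generated modules over a noetherian local ring are isomorphic if their completions are (\cite[2.5.8]{EGA}).

\section{local duality for categorical models}

We show that the mere existence of a fully faithful functor imposes a duality on the sheaves of morphisms, even after \'etale base change.

\begin{Lem}\label{embedding}
Let $\mathcal{X}$ be either $[\C^n/G]$ for a finite subgroup $G\subset SL(n,\C)$, or a smooth projective $n$-fold with trivial canonical bundle. Let $\D$ be a categorical model of an $n$-dimensional variety. If there is a fully faithful functor $\Phi:\D\to D^b(\coh(\mathcal{X}))$, then $\D$ is Calabi--Yau.
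\end{Lem}

\begin{proof}
Condition (1) holds in $D^b(\coh(\mathcal{X}))$, hence in $\D$.

Let $A$ be supported at a closed point. Then $\Hom(A,A)$ is finite dimensional by (a). If $\mathcal{X}=[\C^n/G]$, the ring of invariants acts on $\Phi(A)$ through this finite dimensional algebra, so $\Phi(A)$ has finite support. Thus $\Phi(A)$ has proper support in both cases. Since $\omega_{\mathcal{X}}$ is trivial, condition (2) is Serre duality on $\mathcal{X}$.
\end{proof}

\begin{Prop}\label{duality}
Let $\D$ be a Calabi--Yau categorical model of a normal Gorenstein variety $Y$. Let $\pi:U\to Y$ be \'etale with $U$ affine, let $u\in U$ be a closed point, and put $R=\OO_{U,u}$. For $E,F\in\D_U$, set
\[
P=\HOM_U(E,F)_u,\qquad P'=\HOM_U(F,E)_u.
\]
Then $P,P'\in D^b(\mathrm{mod}\,R)$, and $H^i(P')\cong\Ext^i_R(P,R)$ as $R$-modules for every $i$.
\end{Prop}

\begin{proof}
Let $n=\dim Y$ and $y=\pi(u)$. Shrinking $U$, we assume that $\pi^{-1}(y)=\{u\}$. Choose a system of parameters $x_1,\dots,x_n$ of $\OO_{Y,y}$. Let $K_j\in\Perf(Y)$ be the Koszul complex of $x_1^j,\dots,x_n^j$, placed in degrees $-n,\dots,0$ and extended by zero from a small neighbourhood of $y$. The $K_j$ form an inverse system. We use the same notation for their pull-backs to $U$.

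Suppose that one of two objects of $\D$ is supported at $y$. Then the cohomology sheaves of $\HOM_Y$ between them have finite length, and their stalks at $y$ are the groups of morphisms. Hence $\pi^*$ is bijective on these groups.

{\em Step 1}. We prove that $P\in D^b(\mathrm{mod}\,R)$; the same argument applies to $P'$. By Theorem~\ref{linear}~(3), we may assume that $E=\pi^*E_0$ and $F=\pi^*F_0$. The modules $H^i(P)$ are finitely generated by (a). For the Koszul complex $K(x)$ of one element, $H^i(P)/xH^i(P)$ injects into $H^i(P\otimes K(x))$. Applying Nakayama's lemma $n$ times, we see that $H^i(P)\ne0$ implies
\[
\Hom(E_0,F_0\otimes K_1[i])=H^i(P\otimes K_1)\ne0.
\]
This happens for only finitely many $i$.

{\em Step 2}. We transport Serre duality to $U$. For $A\in\D$ supported at $y$, let $t_A:\Hom(A,A[n])\to\C$ be the functional corresponding to the identity of $A$. By bifunctoriality, the duality in Definition~\ref{CY} is given by the pairing
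\begin{equation}\label{pairing}
\Hom(A,B)\times\Hom(B,A[n])\longrightarrow\C,\qquad(\alpha,\beta)\longmapsto t_A(\beta\alpha).
\end{equation}
Moreover $t_A(\beta\alpha)=t_B(\alpha[n]\beta)$ when $B$ is also supported at $y$.

The functor $\pi^*$ is fully faithful on the idempotent complete category of objects supported at $y$. Its essential image is therefore a thick subcategory $\mathcal{T}\subset\D_U$, and we transport the functionals $t_A$ to $\mathcal{T}$. By Theorem~\ref{linear}~(3), we have $E\otimes K_j\in\mathcal{T}$ for every $E\in\D_U$.

Formula \eqref{pairing} now defines a pairing for $A\in\mathcal{T}$ and $B\in\D_U$, functorial in both. It is perfect when $B$ is pulled back from $Y$. The objects $B$ for which it is perfect after every shift form a thick subcategory. Hence it is perfect for all $B\in\D_U$.

{\em Step 3}. Taking $A=E\otimes K_j$ and $B=F[n-i]$, we obtain isomorphisms of finite dimensional spaces
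\[
H^i(P'\otimes K_j)\cong H^{n-i}(P\otimes K_j^\vee)^*.
\]
They are $R$-linear by functoriality in $B$, and compatible with the transition maps by functoriality in $A$. The inverse limit on the left is the completion of $H^i(P')$. The inverse limit on the right is $H^{n-i}_{\m}(P)^*$, which is the completion of $\Ext^i_R(P,R)$ by local duality. The two modules have isomorphic completions, so they are isomorphic.
\end{proof}

\section{non-split nodes}

A three-dimensional ordinary double point has two small resolutions. We consider points of codimension three at which monodromy exchanges them.

\begin{Defn}\label{node}
A point $\eta_0$ of codimension three on a normal variety $Y$ is a \emph{non-split node} if there exist
\begin{itemize}
\item an \'etale morphism $U\to Y$ with $U$ affine, and a point $\eta\in U$ over $\eta_0$,
\item an involution $\sigma$ of $U$ over $Y$ with $\sigma(\eta)=\eta$, and
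\item generators $a,b,c,d$ of the maximal ideal of $\OO_{U,\eta}$,
\end{itemize}
such that $ab=cd$ and $\sigma^*$ maps the ideal $(a,c)$ to the ideal $(a,d)$.
\end{Defn}

In this situation the completion of $\OO_{U,\eta}$ is $k(\eta)[[a,b,c,d]]/(ab-cd)$, because it is a three-dimensional quotient of this domain.

\begin{Lem}\label{disc}
Suppose that $\OO_{Y,\eta_0}=B/(f)$, where $(B,\m)$ is the local ring of a smooth variety at a point of codimension four and $f\in\m^2$. If the quadratic part of $f$ is non-degenerate and its discriminant is not a square in $k(\eta_0)$, then $\eta_0$ is a non-split node.
\end{Lem}

\begin{proof}
Write $f$ as a quadratic form in generators of $\m$ with coefficients in $B$, and diagonalize it over $B$. We get $f=\sum_{i=1}^4u_iz_i^2$ with units $u_i$ and generators $z_i$ of $\m$. Adjoin $\alpha,\beta$ with $\alpha^2=-u_2/u_1$ and $\beta^2=-u_4/u_3$. This defines an \'etale $(\Z/2)^2$-cover $U$ of an affine neighbourhood of $\eta_0$. Choose $\eta$ over $\eta_0$.

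By assumption the value of $\alpha\beta$ at $\eta$ is not in $k(\eta_0)$. So the stabilizer of $\eta$ contains an element $\sigma$ which changes the sign of $\alpha\beta$. After renumbering, $\sigma$ fixes $\alpha$ and changes the sign of $\beta$. We take
\[
a=u_1(z_1+\alpha z_2),\quad b=z_1-\alpha z_2,\quad c=-u_3(z_3+\beta z_4),\quad d=z_3-\beta z_4.\qedhere
\]
\end{proof}

\begin{Thm}\label{obstruction}
A normal Gorenstein variety with a non-split node has no Calabi--Yau categorical model.
\end{Thm}

For noncommutative crepant resolutions, non-existence results of this type for three-dimensional hypersurfaces are due to Van den Bergh \cite{VdB} and Dao \cite{Dao}. A general model has no abelian category of modules to work with. We use instead a parity argument, of the same kind as the one for the semi-characteristic of a manifold which bounds.

Let $(R,\m)$ be a normal Gorenstein local ring of dimension three. We write $P^\vee=R\Hom_R(P,R)$, and $\ell$ for the length. If $C\in D^b(\mathrm{mod}\,R)$ has cohomology of finite length, put $\chi(C)=\sum(-1)^i\ell(H^i(C))$. If a homomorphism $\phi$ has kernel and cokernel of finite length, put $\ind\phi=\ell(\ker\phi)-\ell(\coker\phi)$. This number is additive under composition.

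Suppose that the restriction of $P\in D^b(\mathrm{mod}\,R)$ to the punctured spectrum is a line bundle placed in degree $0$. Let $M$ be the module of sections of this line bundle. It is reflexive of rank one, and there is a natural map $\epsilon_P:H^0(P)\to M$. We define an integer
\[
\iota(P)=\ind\epsilon_P+\sum_{i\ne0}(-1)^i\ell(H^i(P)).
\]
It depends only on the isomorphism classes of the modules $H^i(P)$.

\begin{Lem}\label{parity}
$\iota(P)+\iota(P^\vee)=-\ell(\Ext^1_R(M,R))$.
\end{Lem}

\begin{proof}
Let $\phi:P\to Q$ be a morphism in $D^b(\mathrm{mod}\,R)$ which is an isomorphism on the punctured spectrum, and let $C$ be its cone. The long exact sequence of cohomology and the equality $\epsilon_P=\epsilon_Q\circ H^0(\phi)$ give
\[
\chi(C)=-\ind H^0(\phi)+\sum_{i\ne0}(-1)^i\bigl(\ell(H^i(Q))-\ell(H^i(P))\bigr)=\iota(Q)-\iota(P).
\]
The cone of $\phi^\vee:Q^\vee\to P^\vee$ is $C^\vee[1]$. Since $(R/\m)^\vee\cong(R/\m)[-3]$, we have $\chi(C^\vee[1])=\chi(C)$. Therefore
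\[
\iota(P)+\iota(P^\vee)=\iota(Q)+\iota(Q^\vee).
\]
Applying this to both arrows in $P\leftarrow\tau^{\le0}P\to M$, we reduce to the case $P=M$. Here $\iota(M)=0$. The module $\Hom_R(M,R)$ is reflexive, and $\Ext^i_R(M,R)=0$ for $i\ge2$ because $M$ has depth at least two. So $\iota(M^\vee)=-\ell(\Ext^1_R(M,R))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{obstruction}]
Suppose that $\D$ is a Calabi--Yau categorical model. We use the notation of Definition~\ref{node} and put $R=\OO_{U,\eta}$. Let $\Delta$ be the prime divisor on $U$ with ideal $(a,c)$ at $\eta$. Near $\eta$ we have $\Delta+\sigma^*\Delta=\mathrm{div}(a)$.

Pull back the object $O$ of (b) to $U_{\sm}$. It satisfies $\sigma^*O\cong O$. By (c), there is an object $E\in\D_U$ whose restriction to $U_{\sm}$ is $O\otimes\OO(\Delta)$. Set
\[
P=\HOM_U(E,\sigma^*E)_\eta,\qquad P'=\HOM_U(\sigma^*E,E)_\eta.
\]
Apply Proposition~\ref{duality} at a closed point in the closure of $\eta$, and localize. We find that $P,P'\in D^b(\mathrm{mod}\,R)$ and $H^i(P')\cong H^i(P^\vee)$ for all $i$.

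The punctured spectrum of $R$ maps into $U_{\sm}$. The restriction of $P$ to it is the line bundle $\OO(\sigma^*\Delta-\Delta)\cong\OO(-2\Delta)$. So $\iota$ is defined for $P$ and $P'$, and $\iota(P')=\iota(P^\vee)$. On the other hand $P'\cong\sigma^*P$, because $\sigma^2=1$. Since $\sigma^*$ is an automorphism of the local ring $R$, we have $\iota(P')=\iota(P)$. Lemma~\ref{parity} now gives
\begin{equation}\label{half}
2\,\iota(P)=-\ell(\Ext^1_R(M,R)),\qquad M=\OO_U(-2\Delta)_\eta.
\end{equation}

We compute the right hand side after completion. The ring $R$ becomes the completed cone over $Q=\PP^1\times\PP^1$, defined over $k(\eta)$, and $M$ becomes the completion of $\bigoplus_kH^0(Q,\OO(k-2,k))$. By local duality,
\[
\ell(\Ext^1_R(M,R))=\ell(H^2_{\m}(M))=\sum_{k\in\Z}h^1(Q,\OO(k-2,k))=1,
\]
where only $k=0$ contributes. Thus \eqref{half} reads $2\iota(P)=-1$, which is impossible.
\end{proof}

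\begin{Rem}
(1) Suppose that the two small resolutions of a node are defined separately. The direct image of the strict transform of $\OO(-2\Delta)$ has $\iota=0$ for one of them and $\iota=-1$ for the other. A model invariant under $\sigma$ would have to give the average.

(2) The category $\Perf(Y)$ satisfies (a), (b) and the conditions of Definition~\ref{CY}. So (c) is needed in Theorem~\ref{obstruction}.

(3) One might allow $\D$ to be a category of twisted sheaves over $Y_{\sm}$. If the twist is trivial on a dense open subset, as it must be for an equivalence which extends the birational map, then it is trivial on all of $Y_{\sm}$. So (b) still holds.
\end{Rem}

\section{proof of Theorem~\ref{main}}

By Lemma~\ref{embedding} and Theorem~\ref{obstruction}, it is enough to find $G$ such that every terminalization of $\C^n/G$ has a non-split node. A terminalization is Gorenstein, since it has rational singularities and trivial canonical divisor.

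\vskip 1pc

{\em Step 1}. We define the group. Let $\zeta=e^{2\pi i/60}$, and consider the following elements of $SL(4,\C)$:
\[
\begin{split}
h(\xi_1,\xi_2,\xi_3,\xi_4)&=(\zeta\xi_1,\ \zeta^{11}\xi_2,\ \zeta^{19}\xi_3,\ \zeta^{29}\xi_4),\\
s(\xi_1,\xi_2,\xi_3,\xi_4)&=(-\xi_2,\ \xi_1,\ -\xi_4,\ \xi_3),\\
t(\xi_1,\xi_2,\xi_3,\xi_4)&=(-\xi_3,\ -i\xi_4,\ \xi_1,\ -i\xi_2).
\end{split}
\]
Direct calculation gives
\[
shs^{-1}=h^{11},\qquad tht^{-1}=h^{19},\qquad s^2=t^2=h^{30},\qquad(st)^2=h^{15}.
\]
Let $H=\langle h\rangle\cong\Z/60$ and $G=\langle h,s,t\rangle$. Then $\Gamma=G/H\cong(\Z/2)^2$, and its non-trivial elements permute the coordinate axes by the three double transpositions. So $|G|=240$. This is one of the groups $Q(8m,k,l)$ of Milnor \cite{Milnor}.

The squares of the elements $h^ks$, $h^kt$ and $h^kst$ are
\[
h^{12k+30},\qquad h^{20k+30},\qquad h^{30k+15}.
\]
None of these exponents is divisible by $4$, so none of the squares is the identity. Since $H$ acts freely on $\C^4\setminus\{0\}$, so does $G$.

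An element $g\in G\setminus H$ has eigenvalues $\pm e^{2\pi i\alpha}$ and $\pm e^{2\pi i\beta}$, and by freeness we may take $0<\alpha,\beta<1/2$. From $\det g=1$ we get $2\alpha+2\beta=1$. So $g$ has age $2\alpha+2\beta+1=2$. Hence all junior elements of $G$ lie in $H$.

For $n>4$ we let $G$ act trivially on the remaining coordinates. This does not change the ages.

\vskip 1pc

{\em Step 2}. We list the junior elements. They are the points of the lattice
\[
N=\Z^4+\Z\cdot\tfrac1{60}(1,11,19,29)
\]
in the simplex $\{\lambda_j\ge0,\ \sum\lambda_j=1\}$, other than its vertices. Introduce the coordinates
\[
\begin{aligned}
p&=\tfrac32(-\lambda_1+\lambda_2-\lambda_3+\lambda_4),&\qquad q&=\tfrac52(-\lambda_1-\lambda_2+\lambda_3+\lambda_4),\\
r&=\lambda_1-\lambda_2-\lambda_3+\lambda_4,&w&=\lambda_1+\lambda_2+\lambda_3+\lambda_4.
\end{aligned}
\]
On the hyperplane $w=1$, the coordinates $(p,q,r)$ of the four vertices are
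\[
(-\tfrac32,-\tfrac52,1),\quad(\tfrac32,-\tfrac52,-1),\quad(-\tfrac32,\tfrac52,-1),\quad(\tfrac32,\tfrac52,1),
\]
and those of $\frac1{60}(1,11,19,29)$ are $(\frac12,\frac32,0)$. Therefore $N$ is contained in the lattice
\[
\{(p,q,r,w)\mid r,w\in\Z,\ \ p,q\in\tfrac w2+\Z\}
\]
of covolume $1$. The coordinate change has determinant $\pm60$ and $[N:\Z^4]=60$, so the two lattices are equal. The element $s$ acts on $N$ by changing the signs of $p$ and $r$, and $t$ acts by changing the signs of $q$ and $r$.

The simplex meets the planes $r=\pm1$ in two edges. Their edge vectors $(3,\pm5)$ are primitive, so they contain no lattice points except the vertices. It meets $r=0$ in the rhombus $\frac23|p|+\frac25|q|\le1$. Hence the lattice points of the simplex form three $\Gamma$-orbits: the set $S_0$ of vertices, and
\[
S_1=\{(\pm\tfrac12,\pm\tfrac32,0)\},\qquad S_2=\{(\pm\tfrac12,\pm\tfrac12,0)\}.
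\]
Each point of $S_2$ lies in the interior of a segment joining two points of $S_1$.

\vskip 1pc

{\em Step 3}. Let $Y\to X=\C^n/G$ be any $\mathbf{Q}$-factorial terminalization. Put $X'=\C^n/H$, and let $Y'$ be the normalization of $Y$ in the function field of $X'$. Then $\Gamma$ acts on $Y'$ with quotient $Y$. By Theorem~\ref{IR}, the exceptional divisors of $Y'\to X'$ are given by the eight monomial valuations with weights in $S_1\cup S_2$.

Since $X$ is $\mathbf{Q}$-factorial, there is an exceptional Cartier divisor on $Y$ which is ample over $X$. Let $L$ be its pull-back to $Y'$. Then $Y'=\mathrm{Proj}\bigoplus_{k\ge0}H^0(Y',kL)$. Each summand is the ideal of $\OO(X')$ defined by lower bounds on the eight valuations, so it is a monomial ideal. Thus $Y'$ is toric. Its fan is $\Gamma$-invariant, and its rays in $N_{\mathbf{R}}$ are generated by $S_0\cup S_1\cup S_2$.

Let $\tau\subset N_{\mathbf{R}}$ be the cone of this fan which contains $(p,q,r,w)=(0,0,0,1)$ in its relative interior. It is $\Gamma$-invariant, so it is spanned by a union of the orbits $S_j$. If this union included $S_0$ or $S_1$, then $\tau$ would contain $S_1$. The rays through $S_2$ would then lie in $\tau$ without being faces of it, which is impossible in a fan. Hence $\tau$ is the cone over the unit square $S_2$.

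The affine chart of $Y'$ given by $\tau$ is therefore
\[
\{ab=cd\}\times(\C^*)^{n-3}.
\]
Let $\eta$ be the generic point of its closed orbit $\{0\}\times(\C^*)^{n-3}$. It is a point of codimension three, preserved by $\Gamma$. The linear form $r$ vanishes on $\tau$. So the corresponding monomial $z=\xi_1\xi_4/\xi_2\xi_3$ restricts to a non-constant function on the closed orbit. We have
\[
s^*z=1/z,\qquad t^*z=-1/z,\qquad(st)^*z=-z.
\]
Thus $\Gamma$ acts faithfully on $k(\eta)$. It acts freely on an invariant affine neighbourhood $U$ of $\eta$, and $U\to Y$ is \'etale.

Let $\sigma$ be the involution of $U$ given by $s$. It maps the vertex $(\frac12,\frac12,0)$ of the square to the adjacent vertex $(-\frac12,\frac12,0)$. For a suitable naming of the coordinates, the corresponding toric divisors have the ideals $(a,c)$ and $(a,d)$. So the image of $\eta$ in $Y$ is a non-split node. \qed

\section{proof of Theorem~\ref{flop}}

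We construct a flop $X\dashrightarrow Y$ of fourfolds in which $Y$ has a non-split node. Taking the product with an abelian variety gives such a flop in every dimension $n>4$. Lemma~\ref{embedding} and Theorem~\ref{obstruction} then prove the theorem. The construction is modelled on the cone over a nodal quintic del Pezzo threefold, whose two small resolutions are a $\PP^1$-bundle and a quadric bundle (cf.\ \cite{JP}).

\vskip 1pc

{\em Step 1}. Give the variables $x_1,x_2,x_3$ the degree $A=(1,0)$, the variable $w$ the degree $L=(0,1)$, and the variables $y_1,y_2$ the degree $L-A$. We obtain two smooth projective toric fourfolds
\[
M=\{x\ne0,\ (y,w)\ne0\}/(\C^*)^2,\qquad M^+=\{y\ne0,\ (x,w)\ne0\}/(\C^*)^2.
\]
The first is a $\PP^2$-bundle over $\PP^2$, with nef cone spanned by $A$ and $L$. The second is a $\PP^3$-bundle over $\PP^1$, with nef cone spanned by $L$ and $L-A$.

The sections $x_iy_j$ and $w$ of $L$ map both varieties onto the projective cone $\bar M$ over $\PP^2\times\PP^1$. These maps contract
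\[
\Pi=\{y=0\}\cong\PP^2\subset M,\qquad\Lambda=\{x=0\}\cong\PP^1\subset M^+
\]
to the vertex, and are isomorphisms elsewhere. The divisor $-K_M=A+3L$ is very ample.

Let $v$ be an affine coordinate on another $\PP^1$. An anticanonical section of $M\times\PP^1$ has the form
\[
f=\sum_{k=0}^3w^{3-k}f_k(x,y;v),
\]
where $f_k$ has degree $k+1$ in $x$, degree $k$ in $y$, and degree at most $2$ in $v$. We take $f$ general among the sections which vanish on $\Pi\times\{0\}$. Thus
\[
f_0=v\bigl(l_0(x)+v\,l_1(x)\bigr),\qquad f_1(x,y;0)=y_1q_1(x)+y_2q_2(x)
\]
with general linear forms $l_0,l_1$ and general quadratic forms $q_1,q_2$. Let $X\subset M\times\PP^1$ and $Y\subset M^+\times\PP^1$ be the hypersurfaces $f=0$. Both are anticanonical.

\vskip 1pc

{\em Step 2}. The base locus of our linear system on $M\times\PP^1$ is $\Pi\times\{0\}$. Indeed, the sections divisible by $v$ have no common zero where $v\ne0$, and the sections $x_i^4y_j^3$ have none on $(M\setminus\Pi)\times\{0\}$. Along the base locus we set $w=1$ and find
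\[
df=l_0(x)\,dv+q_1(x)\,dy_1+q_2(x)\,dy_2.
\]
This is nowhere zero, because a general line and two general conics have no common point. So $X$ is smooth by Bertini's theorem. By the Lefschetz theorems it is connected and simply connected, and $\mathrm{Pic}(X)=\mathrm{Pic}(M\times\PP^1)$.

Outside the surface $\Lambda\times\PP^1$, the hypersurface $Y$ is isomorphic to an open subset of $X$. Along this surface the differential of $f$ is given by the linear form $f_0$, which vanishes only for $v=0$. So the singular locus of $Y$ is the curve $C=\Lambda\times\{0\}$. In particular $Y$ is a normal Gorenstein variety.

Let $Z$ be the normalization of the common image of $X$ and $Y$ in $\bar M\times\PP^1$. The exceptional locus of $X\to Z$ is the surface $\{f_0=0\}\subset\Pi\times\PP^1$, and that of $Y\to Z$ is the surface $\Lambda\times\PP^1$. Hence both morphisms are small. The class group of $Y$ is then equal to $\mathrm{Pic}(X)$, so it is generated by restrictions of line bundles on $M^+\times\PP^1$. Thus $Y$ is locally factorial, and $\rho(X/Z)=\rho(Y/Z)=1$.

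The divisor $A$ is ample over $Z$ on $X$, and $-A$ is ample over $Z$ on $Y$. Both canonical divisors are trivial. Therefore $X\dashrightarrow Y$ is a flop. The exceptional divisors over $X$ and over $Y$ are the same and have the same discrepancies, so $Y$ is terminal.

\vskip 1pc

{\em Step 3}. Consider the chart $w=y_2=1$, and write $u=y_1$. At the generic point of $C$, the residue field is $\C(u)$, and the maximal ideal of the ambient local ring is $(x_1,x_2,x_3,v)$. The quadratic part of $f$ is
\[
v\,l_0(x)+u\,q_1(x)+q_2(x).
\]
Up to a non-zero constant, its discriminant equals that of the binary form $(uq_1+q_2)|_{l_0=0}$. For general $q_1,q_2$ this is a polynomial of degree two in $u$ with distinct roots, so it is not a square in $\C(u)$. By Lemma~\ref{disc}, the generic point of $C$ is a non-split node. \qed

\end{document}
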